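\documentclass[10pt,oneside]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\df}{def}

\title{\textbf{The graphs of nearly K\"ahler six-manifolds\\ with two-torus symmetry}}
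\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When a two-torus acts on a closed six-manifold preserving an $\SU(3)$-structure, the orbits of dimension less than two form a trivalent graph. We determine the graphs that occur. Every three-edge-colourable trivalent graph, connected or not, comes from a closed simply connected nearly K\"ahler manifold, and no other graph comes from any $\SU(3)$-structure. The examples are obtained by gluing Taub--NUT type metrics along a web in the zero level set of a multi-moment map on $\Sp^3\times\Sp^3$.
\end{abstract}

\tableofcontents

\section{Introduction}

An $\SU(3)$-structure on a six-manifold is a pair $\Phi=(\sigma,\Omega)$ consisting of the fundamental two-form of an almost Hermitian structure and a $(3,0)$-form $\Omega=\psi_++i\psi_-$ with $3\psi_+\wedge\psi_-=2\sigma^3$. We are concerned with the following class, which goes back to Gray \cite{Gray}.

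\begin{definition}
The structure is \emph{nearly K\"ahler} if $d\sigma=3\psi_+$ and $d\psi_-=-2\sigma^2$.
\end{definition}

Suppose a two-torus acts effectively on $M$ and preserves an $\SU(3)$-structure. Russo \cite[Theorem 2.3 and Remark 2.6]{Russo} described the action near each orbit, and deduced that the points with stabiliser of positive dimension project to a trivalent graph in $M/T^2$. We call it the \emph{graph of the action}. In the nearly K\"ahler case it records the critical orbits in the zero level set of the multi-moment map $\nu=\sigma(U_1,U_2)$, where $U_1,U_2$ generate the action.

Russo's theorem is local, and leaves open which graphs arise. The homogeneous examples give the theta graph, $K_4$, $K_{3,3}$, and unions of at most two circles, and the examples of Foscolo and Haskins \cite{FH} add no new graph \cite{Russo}. Zhou \cite{Zhou} has recently constructed infinitely many nearly K\"ahler structures on $\Sp^2\times\Sp^4$, and has described several further families without the analytic details.

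In this article we give the complete answer: \emph{a trivalent graph is the graph of a closed nearly K\"ahler six-manifold if and only if it is three-edge-colourable} (Theorem \ref{main}). Necessity is elementary and holds for all $\SU(3)$-structures. The work lies in the construction.

The starting point is shared with \cite{Zhou}. There one divides $\Sp^3\times\Sp^3$ by a large cyclic group, twists the resulting circle bundle away from two surfaces, and fills in Taub--NUT spaces. We collapse a two-torus instead, and twist along a graph, whose edges are flow lines of vector fields determined by their stabilisers. Such configurations are curved analogues of the webs of \cite{AHK}. At the vertices we insert the Taub--NUT type metrics on $\C^3$ of Yang Li \cite{Li}. The configurations need have no symmetry beyond the torus, and our linear theory differs from that of \cite{Zhou}: we build an approximate right inverse directly. Besides Li's theorem, the main result we quote is the infinitesimal rigidity of $\Sp^3\times\Sp^3$ \cite{MS}.

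Section \ref{general} contains the statement and some linear algebra. In Section \ref{webs} we realise every colourable graph as a web. Sections \ref{approx} and \ref{linear} treat the approximate solution and the linearised equations, and Section \ref{exact} completes the proof.

\section{General results}\label{general}

By a \emph{trivalent graph} we mean a finite disjoint union of circles and of finite graphs whose vertices all have valence three. Multiple edges are allowed. It is \emph{three-edge-colourable} if its edges can be given three colours so that all three appear at each vertex.

\begin{theorem}\label{main}
For a trivalent graph $\Gamma$ the following are equivalent.
\begin{enumerate}
\item $\Gamma$ is the graph of an effective two-torus action preserving a nearly K\"ahler structure on a closed, connected, simply connected six-manifold $M$.
\item $\Gamma$ is the graph of an effective two-torus action preserving an $\SU(3)$-structure on a closed connected six-manifold.
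\item $\Gamma$ is three-edge-colourable.
\end{enumerate}
If these hold and $\Gamma$ has a vertex, there are infinitely many pairwise non-isometric $M$ as in (1), with $b_2(M)=b_1(\Gamma)$ and $b_3(M)=2b_0(\Gamma)+2$.
\end{theorem}

\begin{proof}[Proof that (1)$\Rightarrow$(2)$\Rightarrow$(3)]
The first implication is trivial. The stabiliser along an edge is a circle, so it contains exactly one of the three elements of order two in the torus. Colour the edge by that element. At a fixed point the torus acts as the diagonal torus of $\SU(3)$, and the edges correspond to the coordinate axes. Their colours are $\mathrm{diag}(1,-1,-1)$ and its two permutations.
\end{proof}

\begin{remark}
Thus the Petersen graph and graphs with a bridge never occur. All bipartite and all Hamiltonian trivalent graphs do, and so do all bridgeless planar ones, by the four colour theorem. We do not determine which assignments of stabilisers to the edges occur.
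\end{remark}

The rest of the paper proves (3)$\Rightarrow$(1). A \emph{pair of degree $q$} is $u=(u',u'')$, with $u'$ a real $(q+1)$-form and $u''$ a complex $(q+2)$-form. Given an $\SU(3)$-structure $\Phi$, and pairs $u,e$ of degrees one and two, set
\begin{gather*}
E(\Phi)=(d\sigma-3\psi_+,\ d\Omega+2i\sigma^2),\\
Lu=(du'-3\re u'',\ du''+4i\sigma\wedge u'),\qquad De=(de'+3\re e'',\ de''-4i\sigma\wedge e').
\end{gather*}
The nearly K\"ahler condition is $E(\Phi)=0$, and $L$ is the linearisation of $E$. For $q=1,2$ let
\[
\cK^q=\{u \text{ of degree } q: u''\in\Lambda^{3,q-1}\oplus\Lambda^{2,q},\ u'\wedge\Omega+\sigma\wedge u''=0\}.
\]
For $u\in\cK^1$ write the derivative of $2\sigma^3-3\psi_+\wedge\psi_-$ in the direction $u$ as $(\df u)\sigma^3$. The tangent space to the $\SU(3)$-structures is $\cE^1=\{u\in\cK^1:\df u=0\}$. Put $\cE^2=\cK^2$, and let $e^\perp$ be the component of $e$ orthogonal to $\cE^2$. The identity
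\begin{equation}\label{identity}
E(\Phi)'\wedge\Omega+\sigma\wedge E(\Phi)''=d(\sigma\wedge\Omega)+i(2\sigma^3-3\psi_+\wedge\psi_-)
\end{equation}
and a direct computation give, for every $\SU(3)$-structure,
\begin{equation}\label{bianchi}
E(\Phi)^\perp=0,\qquad DE(\Phi)=0.
\end{equation}
Differentiating, we see that for $u\in\cE^1$ both $(Lu)^\perp$ and $DLu$ are algebraic and bilinear in $u$ and $E(\Phi)$.

For a real covector $\xi\ne0$, the map $X\mapsto\xi\wedge\iota_X\Phi$ followed twice by $\xi\wedge{}$ is a sequence exact at $\cE^1$ and $\cE^2$, as in Goto \cite{Goto}. Indeed, if $u\in\cE^1$ and $\xi\wedge u=0$, then $u''=\xi\wedge\iota_X\Omega$ for some $X$, and a primitive $(1,1)$-form divisible by $\xi$ is zero. If $\xi\wedge v\in\cE^2$, exactness of the Dolbeault symbol lets us remove in turn $(v'')^{0,3}$, $(v'')^{1,2}$ and $v'\wedge\Omega+\sigma\wedge v''$ by adding to $v$ forms divisible by $\xi$. A multiple of $(\xi\wedge J\xi,0)$ then removes $\df v$.

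As observed by Hitchin \cite{Hitchin}, the equations are variational. On a closed manifold put
\[
\mathcal H(\Phi)=\int\sigma\wedge d\psi_-+\tfrac23\sigma^3+\tfrac32\psi_+\wedge\psi_-,\qquad
\langle e,u\rangle=\int\im e''\wedge u'+\im u''\wedge e'.
\]
Since $u''\wedge\Omega=0$ for $u\in\cE^1$, we have $d\mathcal H_\Phi(u)=\langle E(\Phi),u\rangle$. In particular $\langle E(\Phi),\Lie_X\Phi\rangle=0$ for every vector field $X$.

Now let a two-torus act, with generators $U_1,U_2$, and write $\iota_j=\iota_{U_j}$. The \emph{contractions} of an invariant pair are
\[
u^\nu=\iota_2\iota_1u',\qquad u^j=\iota_ju',\qquad u^\beta=\iota_2\iota_1u''.
\]
They commute with $d$ up to sign. Those of $\Phi$ are written $\nu,\alpha_j,\beta$. Where $\nu=0$ and the generators are independent, $\Phi$ has the generalised Gibbons--Hawking form (cf.\ \cite{Zharkov})
\begin{equation}\label{GH}
\sigma=\sum_j\theta^j\wedge\alpha_j+\tfrac i2\det V\,\beta\wedge\bar\beta,\qquad
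\Omega=\zeta^1\wedge\zeta^2\wedge\beta,\qquad \zeta^j=\theta^j+i\sum_lV^{jl}\alpha_l.
\end{equation}
Here $\theta$ is the orthogonal connection and $V^{-1}$ is the metric on the orbits. For a triple of basic forms $c=(b,C_1,C_2)$, with $b$ real of degree $q+1$ and $C_j$ complex of degree $q$, put
\[
S(c)=(b,\ C_1\wedge\iota_1\Omega+C_2\wedge\iota_2\Omega).
\]
The $C_j$ matter only modulo $\beta$, and we take them in a fixed complement to its multiples.

\begin{lemma}\label{sub}
Let $\Phi$ have the form \eqref{GH}. The elements of $\cK^q$ with vanishing contractions are the $S(c)$ with
\begin{equation}\label{cond}
(b-C_1\wedge\alpha_1-C_2\wedge\alpha_2)\wedge\beta=0.
\end{equation}
Let $\cS^q=\{c:S(c)\in\cE^q\}$. If $c\in\cS^2$ and $\xi\wedge S(c)=0$ for a basic covector $\xi\neq0$, then $S(c)\in\xi\wedge S(\cS^1)$.
\end{lemma}

\begin{proof}
A form in $\Lambda^{3,q-1}\oplus\Lambda^{2,q}$ is a combination of $\zeta^1\wedge\zeta^2,\iota_1\Omega,\iota_2\Omega$ with basic coefficients, and $\iota_2\iota_1$ extracts the first coefficient. Since $\sigma\wedge\iota_j\Omega=-\alpha_j\wedge\Omega$, the remaining condition is \eqref{cond}. For the last claim write $S(c)=\xi\wedge u$ with $u\in\cE^1$. Then $u^\nu=0$, and $u^j,u^\beta$ are multiples of $\xi$. They are removed by subtracting a suitable $\xi\wedge\iota_X\Phi$.
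\end{proof}

It will be important that \eqref{cond} involves neither $V$ nor $\theta$.

\section{Webs in the product of three-spheres}\label{webs}

Let $M_0=\SU(2)^3/\SU(2)_\Delta$ carry its homogeneous nearly K\"ahler structure $\Phi_0$.

\begin{prop}\label{hodge}
On $M_0$ there are $\SU(2)^3$-equivariant pseudodifferential operators $P_1,P_2,P_3$ of order $-1$ such that, for sections $u$ of $\cE^1$ and $e$ of $\cE^2$,
\[
u=\Lie_{P_1u}\Phi_0+P_2Lu,\qquad e=LP_2e+P_3De.
\]
\end{prop}

\begin{proof}
The operators $X\mapsto\Lie_X\Phi_0$, $L$, $D$ form a complex which is elliptic at $\cE^1$ and $\cE^2$. By Hodge theory it suffices to prove that it is exact there. At $\cE^1$ this says that all infinitesimal nearly K\"ahler deformations of $M_0$ are Lie derivatives, which is proved in \cite{MS}, building on \cite{MNS}. We deduce exactness at $\cE^2$ by duality (cf.\ \cite{Foscolo}).

Let $e\in\cE^2$ with $De=0$. The cohomology is finite-dimensional, so we may assume that $e$ lies in finitely many isotypic components. For a real three-form $a$ let $Ia$ be the real form with $a+iIa\in\Lambda^{3,0}\oplus\Lambda^{2,1}$. The pairing $Ia\wedge\tilde a$ is symmetric. Given a two-form $b$, put $a=\frac13(db-e')$ and $u=(b,a+iIa)$. Then $Lu=e$ if and only if
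\begin{equation}\label{second}
dIdb+12\sigma\wedge b=3\im e''+dIe'.
\end{equation}
In that case $u\in\cE^1$. Indeed $DLu=0$ says that the $(3,2)$-form $u'\wedge\Omega+\sigma\wedge u''$ has zero real part, and the linearisation of \eqref{identity} then gives $\df u=0$.

The operator on the left of \eqref{second} is symmetric for the wedge pairing, and by the case $e=0$ its kernel consists of the forms $\Lie_X\sigma$. The right-hand side pairs with $\Lie_X\sigma$ to give $3\langle e,\Lie_X\Phi_0\rangle$. Cartan's formula, Stokes' theorem and $De=0$ yield $\langle e,\Lie_X\Phi_0\rangle=3\im\int e''\wedge\iota_X\Omega$, which vanishes by type. Isotypic components are finite-dimensional, so \eqref{second} is solvable.
\end{proof}

For $[g_1,g_2,g_3]\in M_0$ let $x_l=g_l^{-1}ig_l\in\Sp^2$, and let $\mu_1=\langle x_2,x_3\rangle$, $\mu_2=\langle x_3,x_1\rangle$, $\mu_3=\langle x_1,x_2\rangle$. The formulas of \cite[Section 6]{Russo} give, for generators $a,b\in\R^3$ of the diagonal torus $T^3$,
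\[
\sigma(a,b)=\tfrac{2}{3\sqrt3}(a\times b)\cdot\mu,\qquad
g(a,a)=\tfrac49\bigl(|a|^2-a_2a_3\mu_1-a_3a_1\mu_2-a_1a_2\mu_3\bigr).
\]
On the three generators, $\psi_-$ is a non-zero constant times $\det(x_1,x_2,x_3)$. Put
\[
U_1=(1,1,-2),\qquad U_2=(1,-1,0),\qquad Z=(1,1,1),
\]
and let $T=\ft/\Lambda_0$ be the two-torus generated by $U_1,U_2$. Then $\nu$ is a multiple of $\mu_1+\mu_2+\mu_3$. The group $T^3/\{\pm1\}$ acts freely except on the four orbits where the $x_l$ are parallel. On these $\nu\ne0$ and $T$ has finite stabilisers. So $B=M_0/T$ is an orbifold with isolated singularities, and $Q=\nu^{-1}(0)/T$ is a three-manifold on which $Z$ generates a free circle action. The quotient of $Q$ by this action is a two-sphere, the double of the convex set of Gram matrices with $\sum\mu_l=0$.

Write $\alpha_0=\im\beta$, and $\alpha_w=\iota_w\sigma$ for $w\in\ft$. We have $d\nu=3\re\beta$, and on $Q$ (cf.\ \cite{RS})
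\[
d\alpha_0=4\alpha_1\wedge\alpha_2,\qquad d\alpha_1=3\sum_lV^{2l}\alpha_l\wedge\alpha_0,\qquad d\alpha_2=-3\sum_lV^{1l}\alpha_l\wedge\alpha_0.
\]
Define vector fields $X_w$ on $Q$ by $\alpha_0(X_w)=0$ and $\alpha_v(X_w)=\det(w,v)$, where $\det(U_1,U_2)=1$. Put $f_0=\alpha_0(Z)$ and $f_w=\alpha_w(Z)$. The form $\iota_Z(\alpha_0\wedge\alpha_w)$ is closed and descends to the sphere. Hence there are functions $H_w$, linear in $w$, with
\begin{equation}\label{flow}
dH_w=f_0\alpha_w-f_w\alpha_0,\qquad X_wf_0=-4f_w,\qquad X_wf_w=3g(w,w)\det V\,f_0.
\end{equation}
In particular $X_vH_w=\det(v,w)f_0$. The $f_w$ are the linear functions on the plane $\sum\mu_l=0$. So for $w\neq0$ the function $H_w$ has just two critical points on the sphere, both on the equator $f_0=0$. Its other level sets are circles that cross the equator twice, transversally.

Write the circle action on $Q$ additively, with group $\R/\Z$. An orbit of $X_w$ through $p$ returns to the fibre of $p$ at $p+\Theta_w(m)$, where $m=H_w(p)$. The function $\Theta_w$ is analytic on the interval of regular values.

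\begin{lemma}
For $w$ close to $U_1$ the function $\Theta_w$ is not constant.
\end{lemma}

\begin{proof}
It suffices to treat $w=U_1$. The critical points are $\mu=(t,t,-2t)$ with $4t^3+6t^2=1$, where $t=-\frac12$ or $t=\frac12(\sqrt3-1)$. There $U_1\perp U_2$, $|U_2|=\frac23\sqrt{2-2t}$ and $Z=-\frac{4t}{\sqrt3}X_w$. By \eqref{flow} the return time tends to $2\pi|U_2|/\sqrt{12}$. So at the two ends of its interval $\Theta_w$ tends to the flow of $Z$ for time $-\pi\sqrt{2-2t}/6t$, that is
\[
\tfrac\pi3\sqrt3\qquad\text{and}\qquad-\tfrac\pi3\sqrt{(3+\sqrt3)/2}.
\]
Their difference is not a rational multiple of $\pi$, whereas the period of $Z$ is.
\end{proof}

\begin{definition}
Let $\Lambda\subset\ft$ be a lattice. A \emph{web} is an embedding $\Gamma\subset Q$ in which every oriented edge or circle $\gamma$ is a flow line of $X_{w(\gamma)}$ in a regular level set of $H_{w(\gamma)}$, for a primitive \emph{label} $w(\gamma)\in\Lambda$. At each vertex the three outgoing labels must have sum zero and generate $\Lambda$.
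\end{definition}

We mark a point on each circle, and treat the circle as an edge from that point to itself. Orient the edges. A web solves the equations saying that the flow of $X_{w(\gamma)}$ for a time $t_\gamma>0$ takes the tail of $\gamma$ to its head. The unknowns are the vertices and the times. The linearisation $\mathcal J$ takes values in the sum over all edges of the tangent spaces of $Q$ at their heads. Let $\Gamma_1,\dots,\Gamma_k$ be the components. Since the labels balance, the image of $\mathcal J$ is annihilated by the $k$ functionals $\sum_{\gamma\subset\Gamma_a}dH_{w(\gamma)}$. We call the web \emph{regular} if the image equals their common kernel.

\begin{prop}\label{webprop}
Every three-edge-colourable trivalent graph can be embedded as a regular web for which the sets $H_{U_1}(\Gamma_a)$ are disjoint and consist of regular values. The lattice can be chosen so that, for a sequence $\ep\to0$, we have $\Lambda_0\subset\ep\Lambda$ and $\ep\Lambda/\Lambda_0$ acts freely on $M_0$.
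\end{prop}

\begin{proof}
Put $w_1=U_1$ and fix $k$ disjoint open intervals of regular values of $H_{w_1}$. Choose $w_2$ independent of $w_1$, and so close to it that $\Theta_{w_2}$ is not constant and the preimage of each interval contains a regular level set of $H_{w_2}$. We abbreviate the subscripts $w_1,w_2$ to $1,2$. Each component is built over its own interval. A circle is taken to be a closed orbit of $X_2$ with $\Theta_2'\ne0$, which is regular. Consider then a component with vertices.

Call the edges of the first colour \emph{chords}. The other edges form $n$ disjoint cycles of even length. Orient these cycles, and orient the chords so that incoming and outgoing ends are equally many on each cycle. This is possible, because collapsing the cycles to points gives a connected graph with even valences, which has an Eulerian orientation. For a parameter $\tau$, label every chord by $\tau w_1$. Label one edge of each cycle by $w_2$, and the others by the vectors in $w_2+\Z\tau w_1$ forced by balancing. For $\tau>0$ the labels at each vertex generate $\Lambda=\Z\tau w_1+\Z w_2$. We first solve a limiting problem for $\tau=0$.

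\emph{Step 1: the cycles.} The element $(j,j,j)\in\SU(2)^3$ induces an involution $\jmath$ of $Q$. It reverses $Z$ and every $X_w$, preserves $H_w$, and covers the reflection in the equator. Choose nearby, distinct levels $c_1,\dots,c_n$ of $H_2$ such that $\Theta_2'(c_i)\ne0$ and $\Theta_2(c_i)$ generates a subgroup $G_i\subset\R/\Z$ of large prime order $q_i$, the primes being distinct.

The orbit of $X_2$ through a fixed point of $\jmath$ at level $c_i$ is closed and $\jmath$-invariant. Let $p_i(m)$ be its passage over the hemisphere $f_0>0$ adjacent to that point, parametrised by $m=H_1$. The domains of the $p_i$ contain a common interval, on which we may assume $\Theta_1'\neq 0$, and their upper endpoints $m_i$ are distinct. Take another prime $q_0>2n$, and let $C_i$ be the translate of the $i$th orbit by $z_i=i/q_0$. It meets the torus $\{H_1=m\}$ in the points
\begin{equation}\label{points}
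p_i(m)+z_i+g,\qquad \jmath p_i(m)+z_i+g,\qquad g\in G_i.
\end{equation}
To the $l$th vertex of the $i$th cycle assign $g=3l\,\Theta_2(c_i)$. We shall place the vertex at one of the two corresponding points, for some $m$. Whatever these choices, the vertices lie on $C_i$ in the correct cyclic order.

\emph{Step 2: bringing the ends of each chord together.} Choose an analytic curve $o(m)$ of fixed points of $\jmath$ with $H_1(o(m))=m$. Follow the flow of $X_1$ backwards from a point $p$ of level $m$ until it first reaches the fibre of $o(m)$, and call the point reached $o(m)+\varphi(p)$. Put $\varphi_i=\varphi\circ p_i$. Suppose $\Theta_1(m)$ has prime order $q\equiv1$ modulo $q_0q_1\cdots q_n$. Then $q\varphi$ is constant on the orbits at level $m$ and is odd under $\jmath$. Its values at the points \eqref{points} are
\begin{equation}\label{values}
y_i+g,\qquad 2z_i-y_i+g,\qquad\text{where } y_i=q\varphi_i(m)+z_i.
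\end{equation}

We claim that these vectors $(y_1,\dots,y_n)$ become equidistributed in $(\R/\Z)^n$ as $q\to\infty$. At the end $m_i$ of $p_i$, the field $X_2$ is tangent to the level torus of $H_1$ and transverse to $X_1$. Hence $|\varphi_i'(m)|\to\infty$ as $m\to m_i$. Looking at the smallest $m_i$ involved, we see that no non-trivial integer combination $F$ of the $\varphi_i$ is an affine function of $\Theta_1$. Regard $F$ as a function of $\Theta_1$ on a compact subinterval. Van der Corput's second derivative test gives $\sum_pe^{2\pi iqF(p/q)}=o(q)$, and the claim follows from Weyl's criterion.

Decompose the collapsed graph into simple directed cycles. Consider one of them, passing through $C_1,\dots,C_r$ say, where $r\ge1$. It enters $C_i$ at a vertex with element $g_i^-$, and leaves at one with element $g_i^+\ne g_i^-$. Use the first point in \eqref{points} for all these vertices, except the one where the cycle returns to $C_1$, for which we use the second. The equations
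\[
y_i+g_i^+=y_{i+1}+g_{i+1}^-\quad(i<r),\qquad y_r+g_r^+=2z_1-y_1+g_1^-
\]
have determinant $\pm2$, and so have a solution. Choose the remaining $y_l$ generically, and put $a_i=y_i+g_i^+$.

Each $a_i$ occurs exactly twice in the list \eqref{values}. To see this, let $G=\bigoplus G_l$. For $2\le l\le r$ we have $2z_l-y_l\equiv a_i+2(z_l-z_1)\not\equiv a_i$ modulo $G$. The other cosets to consider are $a_l+G_l$ for $l\le r$, and $a_r+G_1$. Since $a_l-a_{l-1}\in G_l\setminus\{0\}$ and the sum is direct, they contain $a_i$ only in the two prescribed ways.

By the claim, there is therefore a level $m^0$ at which the values of $q\varphi$ at the head and tail of each of these chords $\gamma$ differ by a small number $d_\gamma^0\ne0$, of the same sign as $\Theta_1'$. We may also require that the closed intervals between these values be disjoint and contain no other entry of \eqref{values}. Use a different level for each directed cycle.

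\emph{Step 3: the chords.} Translate $C_i$ by a small $\zeta_i$, and move the ends of $\gamma$ to a level $m_\gamma$ near $m^0$. The difference $d^0_\gamma$ becomes $d_\gamma(m_\gamma)+q(\zeta_{\rm head}-\zeta_{\rm tail})$. For $n_\gamma$ in a suitable residue class modulo $q$, the orbit of the tail reaches the head after $n_\gamma$ turns if
\begin{equation}\label{closing}
n_\gamma q\bigl(\Theta_1(m_\gamma)-\Theta_1(m^0)\bigr)=d_\gamma(m_\gamma)+q(\zeta_{\rm head}-\zeta_{\rm tail}).
\end{equation}
We also impose
\begin{equation}\label{balance}
\sum_{\gamma\text{ into }C_i}m_\gamma=\sum_{\gamma\text{ out of }C_i}m_\gamma\qquad(i=1,\dots,n).
\end{equation}
Take $n_\gamma\sim Nd_\gamma^0/(q\Theta_1'(m^0))$ with $N\to\infty$, and write $m_\gamma=m^0+x_\gamma/N$. In the limit, \eqref{closing} reads $x_\gamma=1+q(\zeta_{\rm head}-\zeta_{\rm tail})/d_\gamma^0$. The constant terms in \eqref{balance} cancel along the directed cycles. What remains is the Laplace equation for $\zeta$ on a connected graph with weights of one sign. So $\zeta=0$, $x_\gamma=1$ is a solution which is non-degenerate modulo a common translation, and it persists for large $N$.

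Along the resulting chord, $q\varphi$ moves strictly monotonically, turn by turn, from its value at the tail to its value at the head. Hence the chords are embedded and disjoint, and meet the $C_i$ only at their ends.

\emph{Step 4: positive $\tau$.} Parametrise the chords by the flow of $X_1$. One of the three equations for an edge $\gamma$ says that $H_{w(\gamma)}$ has the same value at its two ends. The sum of these equations around a cycle is $\tau\sum\pm H_1(v)=0$, where $v$ runs over its vertices. Replace one of them by $\sum\pm H_1(v)=0$ on each cycle, and drop one of these $n$ new equations, which follows from the others and those for the chords.

The new system is smooth in $\tau$, is equivalent to the old one for $\tau\neq0$, and has one more unknown than equations. At $\tau=0$ it is solved by Step 3. A solution of its linearisation moves each $C_i$ by a translation, because $\Theta_2'(c_i)\ne0$, and so by Step 3 it is a multiple of $Z$. Thus the linearisation is onto, and we obtain a regular web for all small $\tau>0$.

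Fix one such $\tau$ for all components. Regular webs persist when the basis $(\tau w_1,w_2)$ is perturbed. Let $n_0$ be a common multiple of the orders of the stabilisers of $T$. By density, we may assume that the matrix of this basis in a basis of $\Lambda_0$ is $A/N_0$, with $A$ integral, $A\equiv\mathrm{Id}$ and $N_0\equiv1$ modulo $n_0$. If $1/\ep$ is a multiple of $\det A$ prime to $n_0$, then $\ep\Lambda$ contains $\Lambda_0$ with index prime to $n_0$.
\end{proof}

\section{The approximate structure}\label{approx}

Fix a web as in Proposition \ref{webprop}, and a small regular neighbourhood $B'\subset B$ of it. On $B'$ let $\alpha_j$ denote the horizontal part of $\iota_j\sigma_0$, so that $(\alpha_1,\alpha_2,\beta)$ is a coframe.

We use two complete Calabi--Yau models, on which $\ft/\Lambda$ acts with $\nu=0$. Each has a moment map $\pi$ to $\R^2\times\C$ with $d\pi=(\alpha_1,\alpha_2,\beta)$, and depends on an inner product $G$ on $\ft$, the limit of the metric on the orbits. We regard $X_w$ also as a constant vector in $\R^2\times\C$.

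The \emph{edge model} $Y_{w,G}$ is locally the product of a flat cylinder and Taub--NUT space, with $w$ generating the Taub--NUT circle. We write it on the fixed manifold $\R\times\Sp^1\times\C^2$. It is invariant under translation in the first coordinate $t$ and smooth in $G$, and its connection $\theta$ does not depend on $G$. Its moment map has the form $\pi_G(t,x)=tX_w+n_G(x)$. The Chern class on a sphere linking the line $\R X_w$ is $\pm w$. Once the line is oriented by $X_w$, the sign is independent of $w$ and $G$, by continuity.

The \emph{vertex model} is provided by the following result.

\begin{theorem}[{Li \cite[Chapter 2]{Li}}]\label{Li}
Let $w_1,w_2,w_3$ generate $\Lambda$ and have sum zero. For every $G$ there is a complete invariant Calabi--Yau structure on $\C^3$ whose moment map is proper and sends the coordinate axes to the rays $\R_{\ge0}X_{w_i}$. Let $R=1+|\pi|$, and let $\rho$ be one plus the distance from these rays.
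\begin{enumerate}
\item Where $\rho$ is large, $\pi$ is a principal bundle, $V=G^{-1}+O(\rho^{-1})$ and $d\theta=O(\rho^{-2})$.
\item Far from the origin, a conical neighbourhood of the $i$th ray is identified equivariantly with one in $Y_{w_i,G}$. The structures differ by $O(\rho^{-1/5}R^{-4/5})$, and the moment maps by $O(\rho^{4/5}R^{-4/5})$.
\end{enumerate}
Each derivative improves these estimates by a factor $\rho^{-1}$.
\end{theorem}

We have weakened the exponents for convenience. Li's explicit ansatz differs from the edge model by $O(R^{-1})$, and his correction $i\partial\bar\partial\phi$ satisfies $d\phi=O(\rho^{-c}R^{-1+c})$ for all small $c>0$.

Let $\ep$ run through the sequence in Proposition \ref{webprop}. Rescale the models by $\ep$, so that they are acted on by $T_\ep=\ft/\ep\Lambda$, and put
\[
s=\ep^{1/2},\qquad\kappa=\ep^{2/5}.
\]
Let $r$ be a smoothed distance from $\Gamma$ in $B$, and from now on let $\rho=r+\ep$. A region $r\le C\ep$ is called a \emph{core}. The cut-off function $\chi_h$ equals $1$ for $r\le h$ and $0$ for $r\ge2h$.

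\emph{All tensors are invariant, and constants may contain a fixed power of $|\log\ep|$.} We write $u=O(\phi)$ if $u,\rho\nabla u,\dots,\rho^j\nabla^ju$ and the corresponding scaled H\"older seminorm are $\lesssim\phi$. Here $j=2$ for pairs of degree one and $j=1$ for pairs of degree two. In general $j$ drops by one under differentiation and rises by one on passing to a primitive. The estimates of this section hold for all $j$. At scale $\rho$ all our spaces have uniformly bounded geometry once the orbits are unwrapped, so Schauder estimates are uniform.

\emph{The inner region.} Near each vertex choose a chart whose differential at the vertex is the coframe, and in which the edges are the rays $t\mapsto tX_w$. Such a chart exists. In any chart centred at the vertex the edges satisfy $\gamma_3(t)-\gamma_1(-t)-\gamma_2(-t)=t^2c(t)$ with $c$ smooth, and they are straight in the surface $\gamma_1(x_1)+\gamma_2(x_2)+x_1x_2c(-x_1)$. Fix a metric on $B'$ which is Euclidean in these charts, and a large constant $K$. Over the ball of radius $2Ks$ about the vertex, place the vertex model, with $G$ the metric on the orbit of $M_0$ there.

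Along an edge $\gamma(t)$ let $G(t)$ be the metric on the orbits and $A(t)$ the inverse of the coframe. Change both by $O(s)$ so that they are constant within $3Ks$ of the vertices. At distance more than $Ks$ from the vertices, give $\R\times\Sp^1\times\C^2$ the structure that agrees with $Y_{w,G(t)}$ on the slice at $t$, and set
\[
\pi(t,x)=\exp_{\gamma(t)}\bigl(A(t)\,n_{G(t)}(x)\bigr).
\]
On the overlaps we use Theorem \ref{Li}(2), and interpolate the structures and the maps $\pi$. The structures and the differentials $d\pi$ differ there by $O(\min(\kappa,\ep/\rho))$. This gives a manifold with $\SU(3)$-structure over $\{r\le5s\}$.

\emph{The outer region.} The regular part of $B$ is simply connected, so the $\Lambda$-valued cycle $(\Gamma_a,w)$ bounds there. Hence there is a $\ft/\Lambda$-bundle $F_a$ over $B\setminus\Gamma_a$, trivial near the singular points, with the same Chern classes as the models on the linking spheres. Give it a connection $\vartheta_a$ with curvature $O(r^{-2})$.

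Choose disjoint $Z$-invariant neighbourhoods $N_a\subset B$ of the $\Gamma_a$, each retracting onto a level torus of $H_{U_1}$ in $Q$, and assume $B'$ lies well inside their union. For $b\ne a$ the torus of $N_b$ bounds in $Q\setminus\Gamma_a$. So we may take $(F_a,\vartheta_a)$ to be trivial on $N_b$. The outer manifold is the product, as $T_\ep$-bundles over $B\setminus\Gamma$, of $M_0/(\ep\Lambda/\Lambda_0)$ and the $F_a$. It is smooth, because the finite group acts freely. It has the connection $\theta_0+\ep\sum\vartheta_a$, where $\theta_0$ is that of $M_0$.

Over the shell $3s\le r\le5s$ the inner and outer bundles are isomorphic, since its second cohomology is detected by the linking spheres. Both curvatures are $O(\ep/s^2)$. The shell is covered by simply connected pieces of size $s$, with simply connected overlaps and no triple overlaps. On each piece the connections agree to $O(\ep/s)$ in a suitable gauge. The transition maps then have logarithms $O(\ep)$, so these gauges patch with the same estimate.

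Gluing gives a closed $T_\ep$-manifold $M$, a map $\pi\colon M\to B$, and off a core a connection $\theta$ with $d\theta-d\theta_0=O(\ep/\rho^2)$. The graph of the action is $\Gamma$. Replacing $\theta_0$ by $\theta$ \emph{transfers} invariant tensors between $M_0$ and $M$ off the core, and commutes with $d$ up to a zeroth order term $O(\ep/\rho^2)$. We use the same symbol for a tensor and its transfer. Let $\Phi_\ep$ be the inner structure for $r\le3s$, the transfer of $\Phi_0$ for $r\ge4s$, and an interpolation in between. By construction:
\begin{enumerate}
\item[(A)] $\Phi_\ep=\Phi_0+O(\ep/\rho)$ off the core.
\item[(B)] $E(\Phi_\ep)=O(\kappa/\rho)$.
\item[(C)] Over $B'$ the contractions of $\Phi_\ep$ are $\pi^*(0,\alpha_1,\alpha_2,\beta)+O(\rho+\kappa)$.
\item[(D)] On each piece of size $s$ of $\{r\le3s\}$, the structure $\Phi_\ep$ is within $O(\kappa)$ of a model.
\end{enumerate}

\emph{The obstructions.} On each edge fix a bump function $b_\gamma(t)$ of integral one, supported in the interior and where $f_w\ne0$. This is possible by \eqref{flow}. Choose an edge $\gamma_a$ in each component. Along the support of $b_{\gamma_a}$ let $\xi_a$ be the vector tangent to $Q$ with $\alpha_1(\xi_a)=\alpha_2(\xi_a)=0$ and
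\[
dH_w(\xi_a)=-f_w\alpha_0(\xi_a)=1.
\]
Extend it to a horizontal field in the inner region, with $d\pi_{G(t)}(\xi_a)$ constant on each slice, and cut it off on the core. Put
\[
u_\gamma=b_\gamma dt\wedge\iota_{\partial_t}\Phi_\ep,\qquad u_a=b_{\gamma_a}dt\wedge\iota_{\xi_a}\Phi_\ep,\qquad e_a=\chi_sLu_a.
\]
Then $u_\gamma$ and $u_a$ lie in $\cE^1$. On $r\le2s$ Cartan's formula gives
\begin{equation}\label{obs}
Lu_\gamma=O(1),\qquad Lu_a=-b_{\gamma_a}dt\wedge\Lie_{\xi_a}\Phi_\ep+O(1)=O(\ep/\rho^2).
\end{equation}
Moreover $u_a^\nu=0$ and $\re u_a^\beta=0$, so $(Lu_a)^\nu=0$.

\section{The linearised equations}\label{linear}

On $M$ all operators now refer to $\Phi_\ep$. Let $\|u\|$ and $\|e\|$ be the weighted H\"older norms corresponding to $u=O(1)$ in degree one and $e=O(1/\rho)$ in degree two. Let $\mathcal N(e)$ be $\|e^\perp\|$ plus the norm corresponding to $De=O(1/\rho^2)$.

Call $e$ \emph{admissible} if $(De)'=0$ on $\{r\le s\}$ and $(De)^\nu=0$ everywhere. The pairs $E(\Phi)$, $Lu$ and $e_a$ are admissible. By (B), \eqref{obs} and the sentence following \eqref{bianchi},
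\begin{equation}\label{defects}
\mathcal N(Lu)\lesssim\kappa\|u\|\quad(u\in\cE^1),\qquad\mathcal N(e_a)\lesssim\kappa.
\end{equation}
Let $\delta=\ep^{c_0}$, where the small constant $c_0>0$ is fixed in Section \ref{exact}. Put
\[
\|e\|_*=\|e\|+\delta^{-1}\mathcal N(e),\qquad\omega=1+\delta/\rho.
\]

\begin{prop}\label{inverse}
There is a linear map $e\mapsto(u,\lambda)$ from admissible pairs to sections of $\cE^1$ and vectors in $\R^k$ such that
\[
\|u\|+|\lambda|\lesssim\|e\|_*,\qquad\Bigl\|Lu-\sum\lambda_ae_a-e\Bigr\|\lesssim\delta^{1/2}\|e\|_*.
\]
\end{prop}

All the constructions below are linear in $e$, and we normalise $\|e\|_*=1$. We use two standard facts on $B'$ and $M_0$.

First, a pseudodifferential operator of order $-m$, $m\in\{0,1\}$, maps $O(\rho^l)$ to $O(\rho^{l+m})$ for $-3\le l\le-m$. Near the diagonal this is the Schauder estimate. Away from it, the mean of $\rho^l$ over a ball of radius $d\ge\rho(x)$ about $x$ is $\lesssim d^l$, and one sums $d^{l+m}$ over dyadic $d$.

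Second, a Lipschitz function on $\Gamma$ extends, up to an error $O(\ep)$ on $\Gamma$, to a function $y$ with $dy=O(1)$. To see this, take the Whitney extension \cite{Stein} and mollify it at scale $\rho$. Likewise a Lipschitz one-jet on $\Gamma$, compatible with differentiation along the edges, extends with $\nabla^2y=O(1)$. Whitney's condition holds because intrinsic and extrinsic distances on $\Gamma_a$ are comparable.

\begin{lemma}\label{volume}
Let $u=O(1)$ lie within $O(\rho+\delta)$ of a section of $\cK^1$ with $\df=O(\rho+\delta+\ep/\rho)$. Then there is $\tilde u\in\cE^1$ with $\tilde u=u+O(\rho+\delta+\ep/\rho)$ and $d\tilde u=du+O(\omega)$.
\end{lemma}

\begin{proof}
Changes of size $O(\rho+\delta)$ are harmless. So we need only remove a defect $\phi=O(\ep/\rho)$ supported in $r\le2\ep/\delta$. Write $\phi=\sum\phi_j$ by a partition of unity at scale $s$ along $\Gamma$. Using (D), solve $\Delta F_j=\phi_j$ on the complete model by its Green function $\mathcal G$.

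The model is Ricci-flat, and balls of radius $d$ have volume comparable to $\min(d^6,\ep^2d^4)$. By \cite{LY,CY} we have $|\nabla\mathcal G(x,y)|\lesssim d/\mathrm{Vol}\,B(x,d)$, where $d=d(x,y)$. The mean of $|\phi_j|$ over $B(x,d)$ is $\lesssim\ep/(d+\ep)$. A dyadic sum gives $|dF_j|\lesssim\ep$, and Schauder estimates give $i\partial\bar\partial F_j=O(\ep/\rho)$.

On the model, $(i\partial\bar\partial F_j,0)$ lies in $\cK^1$, and its defect is a fixed multiple of $\phi_j$. Cut these pairs off at scale $s$, away from the support of $\phi_j$, and subtract the appropriate multiple of their sum from $u$. This changes $du$ by $O(\ep/s\rho)$, and the result is within $O(\rho+\delta)$ of $\cE^1$.
\end{proof}

Over $B'$, define the bundles $\cS^q$ by the structure \eqref{GH} with the coframe, connection and orbit metric of $M_0$. This structure equals $\Phi_0+O(\rho)$. For a triple $c$ on $B'$ we form $S(c)$ on $M$ using $\pi^*c$ and $\Phi_\ep$. Note that $S(c)$ is defined on the core as well.

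\begin{lemma}\label{lift}
If $c=O(1)$ is a section of $\cS^1$, then $S(c)$ satisfies the hypothesis of Lemma \ref{volume}, and $dS(c)=S(dc)+O(\omega)$.
\end{lemma}

\begin{proof}
The second component of $S(c)$ has the right type. The other condition for $\cK^1$ is the vanishing of $(b-\sum C_j\wedge\iota_j\sigma)\wedge\Omega$. This form is $O(\rho+\kappa)$ by (C), \eqref{cond} and $\iota_2\iota_1\Omega\wedge\Omega=0$. The defect is $O(1)$ on the core, and $O(\rho+\kappa+\ep/\rho)$ elsewhere by (A). The last claim follows from $d\Omega=O(\omega)$.
\end{proof}

We first solve the equation up to an error that is bounded apart from a small term.

\begin{lemma}\label{local}
There is $u=O(1)$ in $\cE^1$ with $Lu=e+O(\omega)$.
\end{lemma}

\begin{proof}
We may replace $L$ by $d$, cut $e$ off outside $B'$, and discard terms $O(\omega)$. We subtract from $e$ the differentials of pairs satisfying the hypothesis of Lemma \ref{volume}, and apply that lemma at the end. The estimates
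\[
e=O(1/\rho),\qquad e^\perp=O(\omega),\qquad de=O(\omega/\rho)
\]
hold throughout. We start with a large core, and shrink it by a fixed factor at each cut-off.

\emph{Step 1: the core.} Rescale by $1/\ep$. Cover the core by invariant cells. At each vertex take a large ball in $\C^3$. Along the edges take a chain of sets $\{|z|^2+(t-t_0)^2<C\}$, where $z$ are the holomorphic coordinates on Taub--NUT space. For large $C$ there is a partition of unity on the core without triple overlaps, such that each overlap lies in a smaller cell contained in both of its neighbours. Each cell has bounded geometry and no cohomology above degree one. It is uniformly strictly pseudoconvex for an invariant complex structure within $O(\kappa)$ of $J$.

It follows that a form $a$ of degree at least three has an approximate primitive $b$ on a smaller core, with $\|b\|\lesssim\|a\|$ and $\|a-db\|\lesssim\|da\|$. Similarly, if $a$ has type $(p,q)$ with $q\ge2$, there is $b$ with
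\[
\|b\|\lesssim\|a\|,\qquad \|a-\bar\partial b\|\lesssim\|\bar\partial a\|+\kappa\|a\|.
\]
These are H\"older norms, with the usual gain of one derivative. On a single cell, apply the Poincar\'e lemma, or H\"ormander's estimate \cite{Hormander} and interior regularity, first to $da$ or $\bar\partial a$ and then to the closed remainder of $a$. On an overlap, the difference of two primitives has degree at least two, respectively antiholomorphic degree at least one. So it has an approximate primitive in turn, which we cut off in order to patch.

In the rescaled metric $\ep e$ has size $1$, and $\ep e^\perp$ has size $\delta$. The differentials of the two components of $\ep e$ have sizes $\ep$ and $\delta$, the first by admissibility. Let $v$ be an approximate primitive. Adding an exact form to $v''$, we make $(v'')^{0,3}=O(\delta)$. Then $\bar\partial(v'')^{1,2}=O(\delta)$, so in the same way we make $(v'')^{1,2}=O(\delta)$. Now
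\[
v'\wedge\Omega+\sigma\wedge v''=a\wedge\Omega+O(\delta)
\]
for a $(0,2)$-form $a$, and differentiating gives $\bar\partial a=O(\delta)$. Write $a=\bar\partial b+O(\delta)$, and subtract $d(b+\bar b)$ from $v'$. Then $v$ is within $O(\delta)$ of $\cK^1$.

Cut $v$ off and scale back. On the core, $e-dv$ has components $O(1)$ and $O(\delta/\ep)$, which we discard by a cut-off. So we may assume that $e$ vanishes on the core. Admissibility gave $de^\nu=O(1/\rho)$, and this still holds, because only an $O(1)$ term was discarded from $e'$.

\emph{Step 2: the contractions.} Off the core, one can prescribe $u^\nu$, $u^\beta$ and the horizontal parts of the $u^j$ for $u\in\cE^1$, with uniform bounds.

A parametrix for $d$ on $B'$ gives a function $y=O(1)$ with $dy=e^\nu+O(1)$. It is Lipschitz on the core. After subtracting an extension of $y|_\Gamma$ we have $y=O(\ep)$ there, so we can cut $y$ off on the core and keep $dy=e^\nu+O(1)$. Subtract $du$ from $e$, where $u^\nu=y$. Discarding a bounded term, we may assume $e^\nu=0$.

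Now let $a$ be one of the basic two-forms $e^1,e^2,e^\beta$. The parametrix gives a one-form $p=O(1)$ with $dp=a+O(\omega)$. Subtract from $p$ a combination of fixed closed forms, to remove its periods on $\Gamma$. Then subtract the differential of an extension of its primitive on $\Gamma$. After this, $p|_\Gamma$ has a primitive of size $O(\ep)$.

On the core $dp=O(\delta/\ep)$, so on each ball of size $\ep$ we have $p=dy+O(\delta)$. Fix the constant in $y$ by the primitive on $\Gamma$. Then $y=O(\ep)$, and the functions on adjacent balls differ by $O(\delta\ep)$, so they patch. Cut $y$ off and subtract $dy$ from $p$. Now $p=O(\delta)$ on the core, and we cut it off there. We still have $dp=a+O(\omega)$. Subtract from $e$ the differential of a section of $\cE^1$ whose contractions are these forms $p$, with the appropriate signs. We may then assume that all contractions of $e$ vanish.

\emph{Step 3: the remainder.} By (C) and Lemma \ref{sub}, $e=S(c)+O(\omega)$ for a section $c=(b,C_1,C_2)=O(1/\rho)$ of $\cS^2$ that vanishes on the core. From $de=O(\omega/\rho)$ we see that $db$ and $dC_j\wedge\beta$ are $O(\omega/\rho)$. By the exactness in Lemma \ref{sub}, there are operators $P,P',P''$ of order $-1$ on $B'$, with $P$ taking values in $\cS^1$, such that
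\[
c=dPc+P'(db,\,dC_1\wedge\beta,\,dC_2\wedge\beta)+P''c
\]
modulo multiples of $\beta$ in the $C_j$. The last two terms are $O(\omega)$, and $Pc=O(1)$. The multiples of $\beta$ contribute $O(\omega)$ to $S$, since $\pi^*\beta\wedge\iota_j\Omega=O(\rho+\kappa)$. Lemma \ref{lift} gives $e=dS(Pc)+O(\omega)$. Finally we cut off all the primitives outside $B'$, at a cost $O(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inverse}]
By Lemma \ref{local} and \eqref{defects}, we may assume that $e$ is admissible, $e=O(\omega)$ and $\mathcal N(e)\lesssim\delta$. Transfer $(1-\chi_\delta)e$ to $M_0$ and project it to $\cE^2$. The result $e_0$ satisfies $e_0=O(1)$, $e_0=e+O(\delta/\rho)$ and $De_0=O(\delta/\rho^2)$. By Proposition \ref{hodge}, $u_0=P_2e_0$ satisfies
\[
u_0=O(1),\qquad\nabla u_0=O(1),\qquad Lu_0=e_0+O(\delta/\rho).
\]
We shall change $u_0$ by a Lie derivative so that it can be continued across the core.

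Consider the one-form $\ell=(Lu_0)^\nu=du_0^\nu-3\re u_0^\beta$ on $B'$. Both $\ell$ and $d\ell$ are bounded. We claim that the integral of $\ell$ over any arc of an edge is $O(h)$, where $h=\delta^{1/2}$. Shorten the arc by $h$ at each end, and push it a distance comparable to $h$ off $\Gamma$. This changes the integral by $O(h)$, and on the new arc $\ell=e^\nu+O(\delta/h)$. On $M$ the form $e^\nu$ vanishes at the points with stabiliser of positive dimension, and $de^\nu=-3\re e^\beta=O(\omega)$. Stokes' theorem on a strip of width $h$ joining the new arc to those points proves the claim.

Hence there is a function $y$ on $\Gamma$, equal to $u_0^\nu$ at the vertices, such that along the edges
\begin{equation}\label{jet1}
dy=3\re u_0^\beta+c_\gamma'b_\gamma dt,\qquad c'_\gamma=O(h),\qquad y=u_0^\nu+O(h).
\end{equation}
Write $p_0=\im u_0^\beta$, and let $p_1,p_2$ be the horizontal parts of $u_0^1,u_0^2$. We look for a continuous vector field $X$ along $\Gamma$ with $d\nu(X)=y$, and constants $c_\gamma,\lambda_a$, such that along each edge
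\begin{equation}\label{jet2}
d(\alpha_i(X))+\iota_Xd\alpha_i=p_i-\alpha_i\bigl(c_\gamma X_w+\lambda_a\xi_a\bigr)b_\gamma dt\qquad(i=0,1,2).
\end{equation}
The term $\lambda_a\xi_a$ is present only on $\gamma_a$. Evaluated on $X_w$, this is a linear ordinary differential equation for the part of $X$ tangent to $Q$, with homogeneous part $[X_w,X]=0$. By variation of constants it reduces to a linear system for the $c_\gamma$ and the values of $X$ at the vertices, with matrix $\mathcal J$. The web is regular, the flow preserves $H_w$, and $dH_w(\xi_a)=1$. So the $\lambda_a$ account for the cokernel, and there is a solution of size $O(1)$.

Now read \eqref{jet1} and \eqref{jet2} as formulas for the full differentials of $d\nu(X)$ and $\alpha_i(X)$ at the points of $\Gamma$. They define a Lipschitz one-jet. Extend it to a vector field supported in $B'$, and lift this horizontally. The pair $u_1=u_0-\Lie_X\Phi_0$ satisfies $Lu_1=Lu_0$ and $\nabla u_1=O(1)$. On $\Gamma$, its contractions agree up to $O(h)$ with those of $\sum b_\gamma dt\wedge\iota_{c_\gamma X_w+\lambda_a\xi_a}\Phi_0$. By Lemma \ref{sub} there is therefore a section $c$ of $\cS^1$, compactly supported in $B'$ and with $c,\nabla c=O(1)$, such that
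\[
u_1=S(c)+\sum c_\gamma u_\gamma+\sum\lambda_au_a+O(h)\qquad\text{on } s\le r\le2s.
\]
Let $u_2$ be the sum of the first three terms, with $S(c)$ corrected by Lemmas \ref{volume} and \ref{lift}. It is defined on all of $\{r\le2s\}$, and there $Lu_2=\sum\lambda_aLu_a+O(\omega)$ by \eqref{obs}. In this region $\omega\lesssim\delta/\rho$. So the projection $u$ of $\chi_su_2+(1-\chi_s)u_1$ to $\cE^1$ satisfies $Lu=e+\sum\lambda_ae_a+O(h/\rho)$.
\end{proof}

\section{The exact structure}\label{exact}

We solve the equation up to the obstructions $e_a$, for all rotations of the components of the web, and then choose the rotations variationally. This follows the usual pattern of a Lyapunov--Schmidt reduction.

For $z\in(\R/2\pi\Z)^k$, move $\Gamma_a$, the bundle $F_a$ with its connection and trivialisations, and all the gluing data in $N_a$, by $\exp(z_aZ)$. This gives a smooth family of manifolds with structures $\Phi_\ep$ over the $k$-torus. All the estimates above are uniform in $z$.

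Let $\phi_a$ be a $Z$-invariant function supported in $N_a$ and equal to $1$ near $B'\cap N_a$. Lifts of the commuting flows of the fields $\phi_aZ$ identify nearby members of the family. Two such identifications differ by a fixed diffeomorphism and a gauge transformation. The latter acts algebraically on invariant forms, so differentiating in $z$ costs no derivatives. In these identifications $\Phi_\ep$ and the $e_a$ are independent of $z$ over $B'$. Elsewhere, with $\partial_a=\partial/\partial z_a$, we have $\partial_a\Phi_\ep=\Lie_{\phi_aZ}\Phi_0+O(\ep)$ and $\partial_aE(\Phi_\ep)=O(\ep)$. Let $Z_a$ be the transfer of $\phi_aZ$, cut off on the core. By (A),
\begin{equation}\label{va}
\partial_a\Phi_\ep-\Lie_{Z_a}\Phi_\ep=O(\ep/\rho^2).
\end{equation}

Let $\mathcal A$ be the map of Proposition \ref{inverse}. A map constructed at one value of $z$ serves for all values within distance $\delta$, after projection to $\cE^1$. Using a partition of unity we may thus assume that $\mathcal A$ is smooth in $z$, with derivative bounded by a fixed power of $1/\delta$.

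Put $\mathcal Re=Lu-\sum\lambda_ae_a$, where $(u,\lambda)=\mathcal Ae$. By \eqref{defects}, $\mathcal N(\mathcal Re)\lesssim\kappa\|e\|_*$. Applying Proposition \ref{inverse} to $e$ and to $\mathcal Re$ gives $\|\mathcal R\|_*\lesssim1$ and $\|\mathcal R-\mathcal R^2\|_*\lesssim\delta^{1/2}$. Hence the spectral projection
\[
\Pi=\frac1{2\pi i}\oint_{|\zeta-1|=1/2}(\zeta-1+\mathcal R)(\zeta^2-\zeta+\mathcal R-\mathcal R^2)^{-1}d\zeta
\]
is defined, and $\|\Pi-\mathcal R\|_*\lesssim\delta^{1/2}$. It follows that $\|e-\Pi e\|\lesssim\delta^{1/2}\|e\|_*$, and so
\begin{equation}\label{coercive}
\|e\|\lesssim\|\Pi e\|+\delta^{-1/2}\mathcal N(e)
\end{equation}
for admissible $e$. \emph{From here on, constants may contain a power of $1/\delta$ with exponent independent of $c_0$.} We choose $c_0$ so small that these powers are at most $\ep^{-1/10}$.

Parametrise the $\SU(3)$-structures near $\Phi_\ep$ pointwise as $\Phi(u)=\Phi_\ep+u+O(|u|^2)$, with $u\in\cE^1$. Put
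\[
f(u,\lambda)=E(\Phi(u))-\sum\lambda_ae_a.
\]
This pair is admissible. It is the sum of $E(\Phi_\ep)$, of $Lu-\sum\lambda_ae_a$, and of a remainder which is quadratic in our norms.

\begin{prop}\label{reduced}
For small $\ep$ there are $u,\lambda$, depending smoothly on $z$, such that $f=f(u,\lambda)$ satisfies
\[
\|u\|+\|\partial_au\|+|\lambda|+|\partial_a\lambda|\lesssim\kappa,\qquad\|f\|\lesssim\kappa|\lambda|,\qquad\|\partial_af\|\lesssim\kappa^2.
\]
\end{prop}

\begin{proof}
Consider the equation $\Pi f(\mathcal Ag)+(1-\Pi)g=0$ for an admissible pair $g$. Its linearisation at $0$ is $1+\Pi(\mathcal R-\Pi)$, which is close to the identity in the norm $\|\cdot\|_*$. Its value at $0$, and the $z$-derivative of that value, are $\lesssim\kappa$. The implicit function theorem gives a solution with $\|g\|+\|\partial_ag\|\lesssim\kappa$. Put $(u,\lambda)=\mathcal Ag$, so that $\Pi f=0$.

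The identities \eqref{bianchi} for $\Phi(u)$, together with \eqref{defects}, give $\mathcal N(f)\lesssim\kappa(\|f\|+|\lambda|)$. By \eqref{coercive}, $\|f\|\lesssim\kappa|\lambda|$. Now differentiate the same identities in $z$, noting that $E(\Phi(u))=f$ wherever $\Phi_\ep$ depends on $z$. This gives
\[
\mathcal N(\partial_af)\lesssim\kappa\|\partial_af\|+\kappa^2.
\]
Since $\Pi\partial_af=-(\partial_a\Pi)f$, the last estimate also follows from \eqref{coercive}.
\end{proof}

\begin{prop}
If $\ep$ is small and $z$ is a critical point of $z\mapsto\mathcal H(\Phi(u))$, then $\Phi=\Phi(u)$ is nearly K\"ahler.
\end{prop}

\begin{proof}
Fix $a$, and put $v=\partial_a\Phi-\Lie_{Z_a}\Phi$. For every vector field $X$ we have
\begin{equation}\label{orth}
\Bigl\langle f+\sum\lambda_be_b,\ v-\Lie_X\Phi\Bigr\rangle=0.
\end{equation}
Write $v=v_0+v_1$, where $v_0$ is the pair in \eqref{va} and $v_1=O(\kappa/\rho)$. We first show that $v_1$ is close to a Lie derivative.

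The pair $v$ is tangent to the $\SU(3)$-structures at $\Phi$, and the linearisation of $E$ at $\Phi$ sends it to $(\partial_a-\Lie_{Z_a})(f+\sum\lambda_be_b)$. Put $\eta=\ep/\rho^2+\kappa^2/\rho$. By Proposition \ref{reduced}, \eqref{obs} and \eqref{va}, $v_1$ lies within $O(\eta)$ of $\cE^1$, and $Lv_1=O(\eta/\rho)$. By (A), the same holds on $M_0$ after cutting $v_1$ off on the core and transferring it. Proposition \ref{hodge} gives a vector field $X=O(\kappa)$ with $v_1=\Lie_X\Phi_0+O(\eta)$. Cut $X$ off on the core and transfer it back. Then
\[
v-\Lie_X\Phi=O(\eta),\qquad v-\Lie_X\Phi=v_0+O(\kappa/\rho).
\]
The orbits have area $\lesssim\ep^2$, so $\int_M\rho^{-3}\lesssim\ep^2$. Near $\Gamma$ we have $v_0=-\Lie_{Z_a}\Phi_\ep$, which vanishes near $\Gamma_b$ for $b\ne a$. Thus \eqref{orth} yields
\begin{equation}\label{final}
|\lambda_a|\,\bigl|\langle e_a,\Lie_{Z_a}\Phi_\ep\rangle\bigr|\lesssim\ep^3\kappa|\lambda|+\ep^2(\ep+\kappa^2)\|f\|\lesssim\ep^{3+1/5}|\lambda|.
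\end{equation}

It remains to compute the pairing on the left. On each slice $t=\mathrm{const}$ of the edge $\gamma_a$, replace $\Phi_\ep$ by the model $Y_{w,G(t)}$. Replace $\xi_a$ and $Z_a$ by fields whose images under $d\pi_{G(t)}$ are constant off the core. This changes the Lie derivatives by $O(1)$, and so the pairing by $O(\ep^3s)$. For two such fields $Y_1,Y_2$, Stokes' theorem on a truncated slice gives
\[
\int\Lie_{Y_1}\psi_-\wedge\Lie_{Y_2}\sigma=\int_\partial\iota_{Y_1}\psi_-\wedge d\iota_{Y_2}\sigma=\pm|\Lambda|\ep^3\,\alpha_0(Y_1)\,\alpha_w(Y_2),
\]
where $|\Lambda|$ is the covolume. Indeed, the boundary is a $T_\ep$-bundle over a linking sphere. By \eqref{GH}, $d\iota_{Y_2}\sigma$ is basic and cohomologous to $-\sum\alpha_j(Y_2)d\theta^j$, and $\iota_{Y_1}\psi_-$ has integral $\pm|\Lambda|\ep^2\alpha_0(Y_1)$ on each fibre. The result does not depend on the truncation, so the factor $\chi_s$ has no effect.

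We have $\alpha_w(\xi_a)=0$ and $\alpha_0(\xi_a)\alpha_w(Z)=-1$. With \eqref{obs}, this gives
\[
\bigl|\langle e_a,\Lie_{Z_a}\Phi_\ep\rangle\bigr|=(1+o(1))|\Lambda|\ep^3.
\]
Since \eqref{final} holds for all $a$, we conclude that $\lambda=0$. Then $f=0$ by Proposition \ref{reduced}, and so $E(\Phi)=0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
The $k$-torus is compact, so a critical point exists. We obtain an invariant nearly K\"ahler structure of class $C^{2,\alpha}$ on $M$, and the graph of the action is $\Gamma$. The metric is Einstein, and hence smooth in harmonic coordinates \cite{DK}. The Killing fields and the Killing form $\sigma$ are then smooth as well.

Let $B^\circ$ be the complement in $B$ of $\Gamma$ and the singular points. It is simply connected, and its preimage in $M$ is a principal bundle whose complement has codimension four. So the fundamental group of a principal orbit maps onto $\pi_1(M)$. If $\Gamma$ has a vertex, the orbits contract to a fixed point, and $M$ is simply connected. In general $\pi_1(M)$ is finite by Myers' theorem, and a finite cover of $T_\ep$ acts effectively on the universal cover, with the same orbit space and the same graph. This proves (1).

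Suppose $\Gamma$ has a vertex. The volume of $M$ is comparable to $\ep^2$, so we obtain infinitely many isometry classes. The regular part of $B$ has $b_2=2$, and the cycles of $\Gamma$ bound in it. Hence $b_2(B^\circ)=2+b_1(\Gamma)$, and the homotopy sequence of the bundle gives $b_2(M)=b_1(\Gamma)$. The Euler characteristic of $M$ is the number of fixed points, which is $2b_1(\Gamma)-2b_0(\Gamma)$. Therefore $b_3(M)=2b_0(\Gamma)+2$.
\end{proof}

\end{document}
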